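\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Erf}{Erf}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ical}{\mathcal{I}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\epsilon}

\newtheorem{Theo}{{\sc Theorem}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
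\newtheorem{defn}[theo]{{\sc Definition}}

\title[Interface asymptotics without symmetry]{Interface asymptotics of partial
Bergman kernels on K\"ahler manifolds without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study partial Bergman kernels for sections of a positive line bundle $L^k$
which vanish to order $kE$ along a subvariety. Ross--Singer and Zelditch--Zhou
proved, in the presence of a holomorphic $S^1$ symmetry, that the density of
states has an error function profile across the interface between the allowed and
forbidden regions. We remove the symmetry, in all dimensions and for all
$C^\infty$ metrics. For a submanifold and small $E$ the law holds along the whole
interface with the optimal remainder $O(k^{-1/2})$. For an arbitrary ideal and
arbitrary $E$, the interfaces lie in the level sets of a Lipschitz function $H$,
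and the law holds wherever $dH$ exists and is not zero.
\end{abstract}

\maketitle

Let $(L,h)\to(M,\omega)$ be a positive Hermitian line bundle over a compact
K\"ahler manifold of dimension $m$, and let $Y\subset M$ be a subvariety. The
subject of this article is the {\it partial Bergman kernel} $\Pi_{k,E}$, the
orthogonal projection onto the holomorphic sections of $L^k$ which vanish to order
at least $kE$ along $Y$. Its normalized density $k^{-m}\Pi_{k,E}(z)$ tends to $0$
in a {\it forbidden region} around $Y$ and to $1$ in an {\it allowed region}. The
problem is to describe the transition between them.

Suppose that $Y$ is the minimum set of a Hamiltonian $H$ generating a holomorphic
$S^1$ action. The (weighted) order of vanishing is then the weight of the action.
The main theorem of Zelditch--Zhou \cite[Theorem 4]{ZZ1}, which extends work of
Ross--Singer \cite{RS}, states that
\begin{equation}\label{LAW}
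k^{-m}\Pi_{k,E}(z)=\Erf\left(\sqrt{4\pi k}\,\frac{H(z)-E}{|\nabla H(z)|}\right)
+O(k^{-1/2})
\end{equation}
along free orbits within $O(k^{-1/2})$ of a regular level $H^{-1}(E)$. Here
$\Erf(x)=(2\pi)^{-1/2}\int_{-\infty}^xe^{-t^2/2}dt$. The case of a divisor $Y$
with no symmetry is singled out as an unsolved problem in the introduction of
\cite{ZZ1}. The later theorem of \cite{ZZ2} on spectral projections of Toeplitz
operators does not apply to it, since the subspaces are not given as spectral
subspaces of such an operator.

We prove that the symmetry is unnecessary. With $H$ defined by a family of
plurisubharmonic envelopes, \eqref{LAW} holds, with the same remainder, in a fixed
punctured neighborhood of every complex submanifold (Theorem \ref{SHARP}). With
remainder $o(1)$ it holds for every ideal and every $E$, at each point of
$H^{-1}(E)$ where $H$ has a non-zero differential (Theorem \ref{INTERFACE}).

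\subsection{Set-up}

Throughout, $M$ is connected, $h$ is $C^\infty$, and $k$ is large. A local
holomorphic frame $e_L$ has $|e_L|^2=e^{-\varphi}$, and $\omega=dd^c\varphi$ with
$dd^c=\frac{i}{2\pi}\pa\dbar$. Gradients and the distance $d$ refer to the metric
$\omega(\cdot,J\cdot)$, and $L^2$ norms to $dV=\omega^m/m!$. A function
$u\not\equiv-\infty$ is $\omega$-psh if $\varphi+u$ is plurisubharmonic (psh) in
each chart.

Fix a coherent ideal sheaf $0\ne\ical\ne\ocal_M$ with zero set $Y$, and a number
$\kappa>0$. Let $\varrho:M\to[0,1]$ be a continuous function which is locally
comparable to $(\sum|f_i|^2)^\kappa$, where the $f_i$ generate $\ical$. For
$E\in\R$ put
\[
\scal_{k,E}=\{s\in H^0(M,L^k):\ |s|^2\varrho^{-kE}\text{ is bounded on }
M\setminus Y\}.
\]
If $\ical$ is the ideal of a submanifold and $\kappa=1$, these are the sections
vanishing to order $\ge kE$ along $Y$. The sum of the weight spaces with weight
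$\geq kE$ of a holomorphic $S^1$ action is also of this form
(Section \ref{CIRCLE}). We write $\Pi_k$ and $\Pi_{k,E}$ for the orthogonal
projections of $L^2(M,L^k)$ onto $H^0(M,L^k)$ and $\scal_{k,E}$. If $f_je_L^k$ is
an orthonormal basis of $\scal_{k,E}$, the kernel and the density are
\[
K_{k,E}(z,w)=\sum_jf_j(z)\overline{f_j(w)},\qquad
\Pi_{k,E}(z)=K_{k,E}(z,z)e^{-k\varphi(z)}.
\]
The role of the Hamiltonian is played by the exhaustion function of Ross--Witt
Nystr\"om \cite{RW1}, which is built from the envelopes of Berman \cite{Be}.

\begin{defn}\label{HDEF}
For $t\in\R$ let $\pcal_t$ be the set of $\omega$-psh functions $u\le0$ such that
$u-t\log\varrho$ is bounded above on $M\setminus Y$. Put
\[
u_t=\sup\pcal_t,\qquad H(z)=\sup\{t:u_t(z)=0\},
\]
with $u_t\equiv-\infty$ if $\pcal_t$ is empty. The allowed region is $\{H>E\}$ and
the forbidden region is $\{H<E\}$.
\end{defn}

\subsection{Asymptotics in the allowed and forbidden regions}

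The first result confines the transition to the set $|H-E|=O(k^{-1/2})$. It
involves no regularity assumption.

\begin{Theo}\label{BULK}
The function $H$ is Lipschitz on $M$. There are constants $C,c>0$, independent of
$k$, $E$ and $z$, such that
\[
\begin{array}{rll}
\Pi_{k,E}(z)&\le Ck^me^{-ck(E-H(z))^2}&\quad\text{if }H(z)\le E,\\[4pt]
\Pi_k(z)-\Pi_{k,E}(z)&\le Ck^me^{-c\sqrt k(H(z)-E)}&\quad\text{if }H(z)\ge E.
\end{array}
\]
\end{Theo}

\subsection{Interface asymptotics}

Suppose that $H$ is differentiable at $z_0$. We say that holomorphic coordinates
centered at $z_0$ and a frame are {\it adapted} if
\begin{equation}\label{ADAPTED}
\varphi(z)=|z|^2+O(|z|^3),\qquad H(z)=H(z_0)+a\Re z_1+o(|z|),\qquad a\ge0 .
\end{equation}
Such a choice always exists, and $a=|\nabla H(z_0)|/\sqrt\pi$.

\begin{Theo}\label{INTERFACE}
Let $\ical$ and $\kappa$ be arbitrary, and let $H$ be differentiable at $z_0$. Put
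$E=H(z_0)$ and $E_k=E+\lambda/\sqrt k$, where $\lambda\in\R$.

{\rm(1)} If $dH(z_0)\ne0$, then in adapted coordinates
\begin{equation}\label{KERNEL}
\lim_{k\to\infty}k^{-m}K_{k,E_k}\Big(\frac\zeta{\sqrt k},\frac\eta{\sqrt k}\Big)
=e^{\zeta\cdot\bar\eta}\,\Erf\Big(\zeta_1+\bar\eta_1-\frac{2\lambda}a\Big),
\end{equation}
locally uniformly in $\zeta,\eta\in\C^m$. In particular, if
$d(z_k,z_0)=O(k^{-1/2})$,
\[
k^{-m}\Pi_{k,E}(z_k)=
\Erf\left(\sqrt{4\pi k}\,\frac{H(z_k)-E}{|\nabla H(z_0)|}\right)+o(1).
\]

{\rm(2)} If $dH(z_0)=0$, then $k^{-m}\Pi_{k,E_k}(z_0)$ tends to $1$ for
$\lambda<0$ and to $0$ for $\lambda>0$.
\end{Theo}

Since $H$ is Lipschitz, Rademacher's theorem and the coarea formula turn this into
an unconditional statement.

\begin{cor}
Theorem \ref{INTERFACE} applies at almost every $z_0\in M$. For almost every $E$,
the limit \eqref{KERNEL} holds at almost every point of $H^{-1}(E)$ with respect to
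$(2m-1)$-dimensional Hausdorff measure.
\end{cor}

The next theorem gives the remainder. For a submanifold $Y$, let $\Lambda>0$ be
the canonical radius of \cite{RW2}. The function $H$ is smooth on the neighborhood
$\{H<\Lambda\}$ of $Y$, and has no critical points there outside $Y$ (see
Theorem \ref{RWN}).

\begin{Theo}\label{SHARP}
Assume one of the following.
\begin{itemize}
\item[(a)] $\ical$ is the ideal of a connected complex submanifold $Y$ of any
codimension, $\kappa=1$, and $\kcal$ is a compact subset of
$\{H<\Lambda\}\setminus Y$.
\item[(b)] $(\ical,\kappa)$ is associated with a Hamiltonian holomorphic $S^1$
action as in Section \ref{CIRCLE}, and $\kcal$ is a compact set containing no
fixed point.
\end{itemize}
Then there is a constant $C$ such that, for all $z\in\kcal$ and all $E\in\R$,
\[
\left|k^{-m}\Pi_{k,E}(z)-
\Erf\left(\sqrt{4\pi k}\,\frac{H(z)-E}{|\nabla H(z)|}\right)\right|
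\le\frac C{\sqrt k}.
\]
\end{Theo}

Case (b) recovers \cite[Theorem 4]{ZZ1}; the new case is (a). The bound cannot be
replaced by $o(k^{-1/2})$. Indeed, $\Pi_{k,E}$ is constant in $E$ on intervals of
length $1/k$, and near $E=H(z)$ the $\Erf$ term varies by an amount of order
$k^{-1/2}$ on such an interval.

\subsection{Related work, the method of proof, and open problems}

Without symmetry and for $m\ge2$, Berman \cite{Be} identified the allowed region
and the weak limit of the density. Coman--Marinescu \cite{CM} proved, for small
$E$, exponential decay near $Y$ and the full expansion away from $Y$. Finski
\cite{Fi} studied the operator attached to a general submultiplicative filtration
(our $A_k$ below) and related it to a Toeplitz operator at leading order. These
results do not reach the scale $k^{-1/2}$. Shabtai \cite{Sh} and Ioos \cite{Io}
obtained off-diagonal asymptotics under $S^1$ symmetry. For $m=1$ and real
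analytic data, the $\Erf$ law without symmetry is due to Hedenmalm--Wennman
\cite{HW1,HW2}, and Cronvall--Wennman \cite{CW} found a direct approach to it.
Molag \cite{Mo} conjectured the kernel \eqref{KERNEL} for polynomial Bergman
kernels on $\C^m$, and proved it for product and for radial weights. We know of no
earlier transition law for vanishing order with a general metric in dimension
$m\ge2$.

The upper bound in Theorem \ref{INTERFACE} uses a Paley--Wiener argument which we
take from \cite{CW}. Its input is the second order behavior of $u_E$ at the
interface. For $m\geq2$ this is a free boundary problem for the homogeneous
Monge--Amp\`ere equation, and we determine the behavior from the differentiability
of $H$ at one point. The tools are a compactness estimate (Lemma \ref{TRANSPORT})
and a Liouville theorem (Lemma \ref{LIOUVILLE}). The first uses Kiselman's
attenuation of singularities \cite{Ki2} and Demailly's gluing \cite{De}, in the
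spirit of \cite{BD}. For ample test configurations, the Lipschitz continuity of
the analogue of $H$ is contained in \cite{CTW}. The second compares a maximal
function with its holomorphic reparametrizations, a device going back to
\cite{BT}.

For the lower bound we do not construct sections. We show that the upper bound
already has the smallest possible mean, by an operator inequality
(Proposition \ref{LOWER}). That inequality is derived from Berndtsson's positivity
theorem \cite{Bn} by a maximum principle of the kind used in \cite{BL,DLR}. For
Theorem \ref{SHARP}, the holomorphic discs of \cite{RW2} supply the reverse
operator inequality.

We do not treat points where $H$ is not differentiable, and we obtain no rate of
convergence outside the cases of Theorem \ref{SHARP}. We also do not know whether
smoothness of a single interface, which is the hypothesis of the conjectures in
\cite{Mo}, can replace differentiability of $H$.

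\section{Vanishing order, envelopes and geometric quantization}

\subsection{The order operator}

By Hironaka's theorem there is a modification $\mu:M'\to M$, with $M'$ smooth,
such that $\ical\cdot\ocal_{M'}=\ocal(-\sum n_iD_i)$, where $n_i\ge1$ and the
prime divisors $D_i$ have simple normal crossings. Put $d_i=\kappa n_i$. Then
$\mu^*\varrho\asymp\prod|w_i|^{2d_i}$, where $w_i$ is a local equation of $D_i$.
Hence
\[
\scal_{k,E}=\{s:\nu(s)\ge kE\},\qquad \nu(s):=\min_i\ \ord_{D_i}(\mu^*s)/d_i .
\]
The {\it order operator} $A_k\ge0$ is the self-adjoint operator on $H^0(M,L^k)$
whose spectral subspace for $[kE,\infty)$ is $\scal_{k,E}$, for every $E$.

\subsection{The envelopes}

A psh function $\psi$ is {\it maximal} on an open set $U$ if, for every open
$\Omega\Subset U$ and every $w$ which is psh near $\overline\Omega$, the inequality
$w\le\psi$ on $\pa\Omega$ implies $w\le\psi$ on $\Omega$. Maximality is preserved
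by locally uniform limits and by the addition of pluriharmonic functions.

Let $T=\sup\{t:\pcal_t\ne\emptyset\}$. It is finite because the Lelong numbers of
$\omega$-psh functions are bounded. By definition $u_t$ is concave and
non-increasing in $t$, and $u_t=0$ for $t\le0$. The following facts are standard.

\begin{lem}\label{ENV}
Let $0<t\le T$.
\begin{enumerate}
\item $u_t\in\pcal_t$, and $u_t\le t\log\varrho+C$ with $C$ independent of $t$.
\item $\{u_t=0\}=\{H\ge t\}$. Also $0\le H\le T$, and $H=0$ on $Y$.
\item In any chart, $\varphi+u_t$ is maximal on $\{H<t\}\setminus Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u\in\pcal_t$. On a coordinate polydisc of $M'$, the function
$\mu^*(\varphi+u)-t\sum d_i\log|w_i|^2$ is psh off the divisor and bounded above,
so it is psh. It is bounded by its maximum on the distinguished boundary, where we
use $u\le0$. Thus $u\le t\log\varrho+C$ with a uniform $C$. The upper
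semicontinuous regularization of $u_t$ obeys the same bound, so it lies in
$\pcal_t$ and equals $u_t$. This proves (1) whenever $\pcal_t\neq\emptyset$, and
then $\max u_t=0$.

(2) As $t'\uparrow t$, the functions $u_{t'}$ decrease to an $\omega$-psh function
with maximum $0$ which obeys the bound in (1). So $\pcal_t\ne\emptyset$, even for
$t=T$, and the limit is $u_t$. The assertions follow.

(3) Let $\Omega$ and $w$ be as in the definition. Since
$\max_{\overline\Omega}u_t<0$, the function
$w_\eps=(1-\eps)u_t+\eps(w-\varphi)$ is negative on $\overline\Omega$ for small
$\eps>0$. It is at most $u_t$ on $\pa\Omega$. Hence $\max(u_t,w_\eps)$, extended by
$u_t$ outside $\Omega$, lies in $\pcal_t$. Therefore $w\le\varphi+u_t$ wherever
$u_t$ is finite, and so everywhere in $\Omega$.
\end{proof}

\subsection{The Bergman kernel and coherent states}

The coherent state $e_z\in H^0(M,L^k)$ is the unit vector, unique up to a phase,
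which is orthogonal to the sections vanishing at $z$. Thus
\begin{equation}\label{RATIO}
\Pi_{k,E}(z)/\Pi_k(z)=\|\Pi_{k,E}\,e_z\|^2=\|\one_{[kE,\infty)}(A_k)e_z\|^2 .
\end{equation}
We use the following known estimates, all uniform in $z$. For some $\beta>0$,
\begin{equation}\label{AGMON}
\Pi_k(z)=k^m(1+O(k^{-1})),\qquad |e_z(w)|^2\le Ck^me^{-2\beta\sqrt k\,d(z,w)};
\end{equation}
see \cite{BBS,MM}. Next take coordinates $w$ centered at $z$ with
$\varphi=|w|^2+O(|w|^3)$. Let $k^{m/2}F_k(\zeta)$ be the coefficient of $e_z$ in
the unit frame $e_L^k/|e_L^k|$ at $w=\zeta/\sqrt k$. For a suitable phase and a
small $\eps_0>0$,
\begin{equation}\label{NEAR}
\big|\pa^\alpha\big(F_k-e^{-|\zeta|^2/2}\big)\big|
\le Ck^{-1/2}e^{-c|\zeta|^2}+O(k^{-\infty}),
\qquad|\zeta|\le\eps_0\sqrt k,
\end{equation}
for real derivatives of order $|\alpha|\le1$. This is the Boutet de
Monvel--Sj\"ostrand parametrix \cite{BSj,BBS}, whose phase in these coordinates is
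$-|w|^2/2+O(|w|^3)$.

If $0\ne s\in\scal_{k,E}$, then $k^{-1}\log(|s|^2/\sup|s|^2)\in\pcal_E$, and
$\sup|s|^2\le Ck^m\|s\|^2$. Since $\Pi_{k,E}(z)$ is the maximum of $|s(z)|^2$ over
the unit ball of $\scal_{k,E}$, we obtain the Bernstein--Walsh inequality
\begin{equation}\label{BW}
\Pi_{k,E}(z)\le Ck^me^{ku_E(z)} .
\end{equation}

\subsection{The Kostant operator}

For real $f\in C^\infty(M)$, let $g^\theta$ be the flow of the Hamiltonian vector
field $X=\frac1{2\pi}J\nabla f$, and put
\[
B_k=kf-i\nabla_X,
\]
where $\nabla_X$ is the Chern covariant derivative. This is $k$ times the operator
used in \cite{ZZ1}. It generates a unitary group on $L^2(M,L^k)$: the value of
$e^{i\theta B_k}s$ at $z$ is $e^{ik\theta f(z)}$ times the parallel transport of
$s(g^\theta z)$ back along the orbit. We regard $B_k$ as a self-adjoint operator on
$L^2(M,L^k)$. It commutes with multiplication by bounded $g^\theta$-invariant
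functions, but in general it does not preserve $H^0(M,L^k)$.

\begin{lem}[cf. \cite{Tu}]\label{TUYNMAN}
For unit vectors $s\in H^0(M,L^k)$,
\[
\Big|\lan B_ks,s\ran-k\int_Mf|s|^2dV\Big|\le C,\qquad
\|(1-\Pi_k)B_ks\|\le C,\qquad\|B_ks\|\le Ck .
\]
\end{lem}

\begin{proof}
Let $\xi=-iX^{1,0}=\varphi^{p\bar q}f_{\bar q}\pa_p$, so that
$B_ks=kfs+\nabla_\xi s$. The pointwise inner product of $\nabla_\xi s$ with $s$ is
$\xi|s|^2$, and integration by parts gives the first estimate. Integrating the
Laplacian of $|s|^2$ gives $\|\nabla s\|^2\le Ck$, and hence the third. In
$\dbar B_ks$ the curvature term cancels $ks\,\dbar f$, which leaves
$\dbar B_ks=\dbar\xi^p\otimes\nabla_ps$. H\"ormander's estimate now gives
$\|(1-\Pi_k)B_ks\|^2\le Ck^{-1}\|\dbar B_ks\|^2\le C$.
\end{proof}

\section{Lipschitz continuity of the Hamiltonian}

The next lemma moves a value of the envelope to a nearby point, at the cost of a
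proportional decrease of $t$. It is important for Section \ref{INTSECT} that the
conclusion has no additive error.

\begin{lem}\label{TRANSPORT}
There are $C_0,\delta_0>0$ such that, for $t\in\R$ and $0<\delta\le\delta_0$,
\[
d(z,z')\le\delta\ \text{ and }\ u_t(z')\ge-\delta
\quad\Longrightarrow\quad u_{t-C_0\delta}(z)\ge u_t(z').
\]
\end{lem}

\begin{proof}
We may assume $0<t\le T$, and we write $u=u_t$. Choose finitely many coordinate
balls $V_\alpha'\Subset V_\alpha$, each relatively compact in its chart, such that
the $V_\alpha'$ cover $M$. Scale the coordinates so that, for small $\delta$, the
coordinate $\delta$-ball about a point of $V_\alpha$ contains the geodesic
$\delta$-ball. The constants $N_i$ below do not depend on $t$ or $\delta$.

{\it Local construction.} Work in the chart $\alpha$, and let $\ell_z$ be the Levi
form of $\varphi$ at $z$. Let $b\in\C^m$ and $\tau\in\C$ satisfy $|b|\le1$ and
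$|\tau|<3\delta$. For $(\dot z,\dot\tau)\in\C^m\times\C$,
\[
\ell_{z+\tau b}(\dot z+\dot\tau b)
\le(1+C\delta)\big[(1+\delta)\ell_z(\dot z)+C(1+\delta^{-1})|\dot\tau|^2\big].
\]
So for large $N_1$ the function
$(1+N_1\delta)\varphi(z)+N_1|\tau|^2/\delta-\varphi(z+\tau b)$ is psh in
$(z,\tau)$. Add the psh function $(\varphi+u)(z+\tau b)$ and take the maximum over
$b$, which is upper semicontinuous. With
\[
G_\alpha(z,r)=\max_{|b|\le1}u(z+rb)+N_1r^2/\delta,
\]
we find that $G_\alpha(z,|\tau|)+(1+N_1\delta)\varphi(z)$ is psh in $(z,\tau)$. In
particular $G_\alpha$ is convex in $\log r$. Put $N_2=(1+3N_1)/\log2$ and
\[
w_\alpha(z)=\inf_{0<r<\delta}\big[G_\alpha(z,r)+N_2\delta\log(\delta/r)\big]
-N_1\delta,\qquad z\in V_\alpha .
\]
Then $u-N_1\delta\le w_\alpha\le0$. By Kiselman's minimum principle \cite{Ki1},
$w_\alpha$ is $(1+N_1\delta)\omega$-psh.

Suppose that $z\in V_\alpha$ and $z'$ satisfy the hypothesis of the lemma. Then
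$G_\alpha(z,\delta)\ge u(z')+N_1\delta\ge(N_1-1)\delta$, while
$G_\alpha(z,2\delta)\le4N_1\delta$. By convexity, the slope of $G_\alpha(z,\cdot)$
with respect to $\log r$ is at most $N_2\delta$ for $r<\delta$. Therefore
\begin{equation}\label{NOLOSS}
w_\alpha(z)\ge G_\alpha(z,\delta)-N_1\delta\ge u(z').
\end{equation}

To estimate the singularity of $w_\alpha$, let $z\in V_\alpha\setminus Y$ be
arbitrary and take $r=\frac\delta2\varrho(z)^{1/(2\kappa)}$. Since
$\varrho^{1/(2\kappa)}$ is locally comparable to a Lipschitz function,
$\varrho\le C\varrho(z)$ on the ball of radius $r$ about $z$. Lemma \ref{ENV}(1)
gives
\begin{equation}\label{SING}
w_\alpha\le\Big(t-\frac{N_2\delta}{2\kappa}\Big)\log\varrho+O(1).
\end{equation}

{\it Gluing.} The coordinate changes are Lipschitz, so for some $N_3>1$ we have
$G_\alpha(z,r/N_3)\le G_{\alpha'}(z,r)$ on $V_\alpha\cap V_{\alpha'}$. Hence
$w_\alpha\le w_{\alpha'}+N_4\delta$ there, with $N_4=N_2\log N_3$. Choose smooth
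$\chi_\alpha:M\to[-1,0]$, equal to $0$ on $V_\alpha'$ and to $-1$ near
$\pa V_\alpha$, and put
\[
w(z)=\max_{\alpha:\,z\in V_\alpha}\big(w_\alpha(z)+N_4\delta\chi_\alpha(z)\big).
\]
Near a point of $\pa V_\alpha\cap V'_{\alpha'}$, the term with index $\alpha$ is
dominated by the term with index $\alpha'$. So $w\le0$ is
$(1+N_5\delta)\omega$-psh on $M$. By \eqref{SING} and $t\le T$, the function
$w/(1+N_5\delta)$ lies in $\pcal_{t-C_0\delta}$ for a suitable $C_0$. Given $z,z'$
as in the lemma, choose $\alpha$ with $z\in V_\alpha'$. Then
$u_{t-C_0\delta}(z)\ge w(z)\ge w_\alpha(z)\ge u(z')$ by \eqref{NOLOSS}.
\end{proof}

\begin{cor}\label{LIP}
$H$ is $C_0$-Lipschitz. There is $c>0$ such that $u_E(z)\le-c(E-H(z))^2$ whenever
$E\ge H(z)$.
\end{cor}

\begin{proof}
Taking $t=H(z')$ in Lemma \ref{TRANSPORT} gives $H(z)\ge H(z')-C_0d(z,z')$ for
nearby points. This proves the first assertion.

Let $\Omega$ be the geodesic ball about $z$ of small radius $\delta$, and let
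$t=H(z)+2C_0\delta$, so that $H<t$ on $\overline\Omega$. Choose $\varphi$ with
$\varphi(z)=0$ and $\varphi\ge2c_1d(\cdot,z)^2$, where $c_1>0$ is independent of
$z$. We claim that $u_t(z^*)<-c_1\delta^2$ for some $z^*\in\overline\Omega$. This
is clear if $t>T$ or if $\overline\Omega$ meets $Y$. Otherwise, comparing the
maximal function $\varphi+u_t$ with a constant gives
$0\ge u_t(z)\ge2c_1\delta^2+\inf_{\pa\Omega}u_t$, which proves the claim.

If $u_{t+C_0\delta}(z)\ge-c_1\delta^2$, then Lemma \ref{TRANSPORT} would give
$u_t(z^*)\ge-c_1\delta^2$. So $u_{H(z)+3C_0\delta}(z)<-c_1\delta^2$. This is the
second assertion for small $E-H(z)$. The general case follows since $u_E$ is
non-increasing in $E$ and is $-\infty$ for $E>T$.
\end{proof}

\section{A lower bound for the order operator: Proof of Theorem \ref{BULK}}

We use Berndtsson's theorem \cite[Theorem 1.2]{Bn} in the following form. Let
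$F\to M$ be a line bundle, and let $\psi_\tau$, $\tau\in\C$, be weights on $F$
which define a smooth metric of semipositive curvature over $M\times\C$. Give
$H^0(M,K_M\otimes F)$ the norms $\|s\|_\tau^2=\int_M|s|^2e^{-\psi_\tau}$. Then for
every holomorphic family $\xi(\tau)$ of non-zero linear functionals on this space,
the logarithm of the dual norm $\|\xi(\tau)\|_\tau$ is subharmonic.

\begin{prop}\label{LOWER}
There is a constant $C$, independent of $k$, such that for all $s\in H^0(M,L^k)$
and $\sigma\ge0$,
\begin{align}
\lan e^{-\sigma A_k}s,s\ran&\le e^{C\sigma}\int_Me^{-k\sigma H}|s|^2dV,
\label{EXPINEQ}\\
\lan A_ks,s\ran&\ge k\int_MH|s|^2dV-C\|s\|^2.\label{MEANINEQ}
\end{align}
\end{prop}

\begin{proof}
The two sides of \eqref{EXPINEQ} agree at $\sigma=0$, so \eqref{MEANINEQ} follows
from it by differentiation. To prove \eqref{EXPINEQ}, fix $k_0$ such that the
metric induced by $h$ and $dV$ on $L^{k_0}\otimes K_M^{-1}$ is positive. For
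$\tau\in\C$ and $\sigma=\Re\tau$ put
\[
U_\tau=\max_{t\in k^{-1}\Z\cap[0,T]}(u_t+\sigma t),\qquad
\|s\|_\tau^2=\int_M|s|^2e^{-(k-k_0)U_\tau}dV .
\]
The function $U$ is locally bounded and $\omega$-psh on $M\times\C$. It is a
decreasing limit of smooth $\omega$-psh functions: regularize each $u_t$ by
\cite{BK} and use a regularized maximum. The dual norms decrease along this
approximation. So the conclusion of Berndtsson's theorem, with
$F=L^k\otimes K_M^{-1}$, holds for the norms $\|\cdot\|_\tau$.

We first prove the rough bound
\begin{equation}\label{ROUGH}
\|s\|_\tau^2\ge c_k\,e^{-C_1\sigma}\lan e^{-\sigma A_k}s,s\ran,\qquad\sigma\ge0.
\end{equation}
Here and in the rest of the proof $c_k>0$ may depend on $k$ but not on $\sigma$ or
$s$, and $C_1$ is independent of $k$. For each $i$ choose a coordinate polydisc
$(w,y)$ at a general point of $D_i=\{w=0\}$. There
$\mu^*\varrho\asymp|w|^{2d_i}$, and the density of $\mu^*dV$ is comparable to
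$|w|^{2b_i}$ for some $b_i\ge0$. Expand $\mu^*s=\sum_na_{i,n}(y)w^n$ in a local
frame. By Lemma \ref{ENV}(1), $\mu^*U_\tau\le C$ on the tube
$|w|\le ce^{-\sigma/(2d_i)}$. Integrating over these tubes, we get for each
eigenvalue $j$ of $A_k$
\[
\|s\|_\tau^2\ge c_k\sum_i\sum_{n\le jd_i}e^{-\sigma(n+b_i+1)/d_i}\|a_{i,n}\|^2
\ge c_ke^{-\sigma(j+C_1)}\sum_i\sum_{n\le jd_i}\|a_{i,n}\|^2,
\]
with $L^2$ norms in $y$ and $C_1=\max_i(b_i+1)/d_i$. If the last double sum
vanishes, then $\nu(s)>j$, so the component $s_j$ of $s$ in the $j$-eigenspace is
zero. As $H^0(M,L^k)$ is finite dimensional, the double sum is therefore at least
$c_k\|s_j\|^2$. Summing over $j$ gives \eqref{ROUGH}.

The maximum principle removes the constant $c_k$. Let $\xi$ be a linear functional
of norm one, and put $\xi(\tau)=\xi\circ e^{-\tau(A_k+C_1)/2}$. The subharmonic
function $\log\|\xi(\tau)\|_\tau$ is bounded above on $\Re\tau\ge0$ by
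\eqref{ROUGH}. It vanishes on $\Re\tau=0$, where $U_\tau=0$ and the exponential is
unitary. By the Phragm\'en--Lindel\"of principle it is $\le0$ on the half-plane.
Since $\xi$ is arbitrary, \eqref{ROUGH} holds with $c_k=1$.

Finally, $U_\tau\ge\sigma(H-1/k)$ by Lemma \ref{ENV}(2). Thus
$(k-k_0)U_\tau\ge\sigma(kH-1-k_0T)$, and \eqref{EXPINEQ} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BULK}]
The Lipschitz property and the estimate in the forbidden region follow from
Corollary \ref{LIP} and \eqref{BW}. In the allowed region, \eqref{RATIO} and
\eqref{EXPINEQ} give
\begin{align*}
1-\frac{\Pi_{k,E}(z)}{\Pi_k(z)}&\le e^{\sigma kE}\lan e^{-\sigma A_k}e_z,e_z\ran\\
&\le e^{C\sigma-k\sigma(H(z)-E)}\int_Me^{k\sigma C_0d(z,w)}|e_z(w)|^2dV(w).
\end{align*}
Take $\sigma=\beta/(C_0\sqrt k)$. The integral is then bounded by \eqref{AGMON}.
\end{proof}

\section{Two lemmas in the Bargmann--Fock model}

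From now on we write $\zeta=(\zeta_1,\zeta'')\in\C\times\C^{m-1}$ and
$\zeta_1=x+iy$. We put $x_\pm=\max(\pm x,0)$ and $\mathbf e=(1,0,\dots,0)$.

\subsection{A Liouville theorem}

\begin{lem}\label{LIOUVILLE}
Let $v:\C^m\to\R$ be Lipschitz on each slab $|x|\le R$, with $|v|\le Cx_-^2$.
Suppose that $|\zeta|^2+v$ is psh on $\C^m$ and maximal on $\{x<0\}$. Then
$v=-2x_-^2$.
\end{lem}

\begin{proof}
Put $\psi=v+2x^2$. Then $|\psi|\le Cx^2$, and
$\psi+|\zeta''|^2=|\zeta|^2+v+\Re\zeta_1^2$ is psh on $\C^m$ and maximal on
$\{x<0\}$. We must show that $\psi=0$ on each slab $S=\{-R\le x\le0\}$.

We first prove a comparison principle on $S$. Let $\psi'$ be continuous on $\C^m$
and bounded on $S$. Suppose that $\psi'+|\zeta''|^2$ is psh and that
$\psi'\le\psi$ on $\pa S$. For $0<\eps<1$ the psh function
\[
w_\eps=(1-\eps)(\psi'+|\zeta''|^2)+\eps\big(\Re\zeta_1^2-R^2+\inf_S\psi'\big)
\]
is at most $\psi'+|\zeta''|^2-\eps(y^2+|\zeta''|^2)$ on $S$. So
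$w_\eps\le\psi+|\zeta''|^2$ on the boundary of
$S\cap\{y^2+|\zeta''|^2\le R'\}$ for all large $R'$. By maximality the same holds
inside; the functions are continuous, so it is harmless that this set touches
$x=0$. Letting $R'\to\infty$ and then $\eps\to0$ gives $\psi'\le\psi$ on $S$.

Now let $N>0$, let $\alpha\in\C$ with $|\alpha|\le1$, and put
\[
\Phi(\zeta)=(\zeta_1+\alpha e^{N\zeta_1},\zeta'').
\]
The map $\Phi$ is holomorphic and fixes $\zeta''$, so $\psi\circ\Phi+|\zeta''|^2$ is
psh. On $x=0$ we have $\psi\circ\Phi-\psi\le C|\alpha|^2$. On $x=-R$ we have
$\psi\circ\Phi-\psi\le C_R|\alpha|e^{-NR}$, where $C_R$ is the Lipschitz constant
of $\psi$ on $|x|\le R+1$. The comparison principle gives
\[
\psi\circ\Phi-\psi\le C|\alpha|^2+C_R|\alpha|e^{-NR}\qquad\text{on }S.
\]
At an interior point of $S$ where $\psi$ is differentiable, divide by $|\alpha|$
and let $\alpha\to0$ along each ray. We obtain
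$2|\pa\psi/\pa\zeta_1|\le C_Re^{-N(R+x)}$. Letting $N\to\infty$ shows that
$\pa_x\psi=0$ almost everywhere in $S$. As $\psi$ is Lipschitz and vanishes on
$x=0$, it vanishes on $S$.
\end{proof}

\subsection{A Paley--Wiener estimate}

For $m=1$ the next lemma is the spectral embedding of \cite{CW}; compare also
\cite{Mo}.

\begin{lem}\label{PW}
Let $t\in\R$, and let $f$ be an entire function on $\C^m$ such that
\[
\pi^{-m}\int_{\C^m}|f|^2e^{-|\zeta|^2}\le1,\qquad
|f|^2\le Ce^{|\zeta|^2-2(t-x)_+^2}.
\]
Then $|f(\zeta)|^2e^{-|\zeta|^2}\le\Erf(2x-2t)$ for all $\zeta$.
\end{lem}

\begin{proof}
The Heisenberg group acts on $|f|^2e^{-|\zeta|^2}$ by translations, so it suffices
to treat $\zeta=0$ for every $t$. Put $F(\zeta_1)=f(\zeta_1,0)e^{\zeta_1^2/2}$. The
sub-mean value inequality in $\zeta''$ gives
$\pi^{-1}\int_\C|F|^2e^{-2x^2}\le1$. Thus $F$ is square integrable on vertical
strips, so $F(\zeta_1)=\int_\R e^{\zeta_1\xi}g(\xi)d\xi$ for some $g$. By
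Plancherel's theorem,
\[
\sqrt{2\pi}\int_\R|g|^2e^{\xi^2/2}d\xi=\pi^{-1}\int_\C|F|^2e^{-2x^2}\le1 .
\]
The growth hypothesis says that $Fe^{-2t\zeta_1}$ is bounded on $x\le t$. By the
Paley--Wiener theorem, $g$ is supported in $[2t,\infty)$. The Cauchy--Schwarz
inequality gives
$|F(0)|^2\le(2\pi)^{-1/2}\int_{2t}^\infty e^{-\xi^2/2}d\xi=\Erf(-2t)$.
\end{proof}

\section{Interface asymptotics: Proof of Theorem \ref{INTERFACE}}\label{INTSECT}

In this section $H$ is differentiable at $z_0$, $E=H(z_0)$, and the coordinates
are adapted as in \eqref{ADAPTED}.

\subsection{Scaling limit of the envelopes}

For small $r>0$ put
\[
v_r(\zeta,\lambda)=r^{-2}u_{E+r\lambda}(r\zeta),\qquad
\varphi_r(\zeta)=r^{-2}\varphi(r\zeta).
\]

\begin{prop}\label{BLOWUP}
If $a>0$, then $v_r(\zeta,\lambda)\to-2(\lambda/a-x)_+^2$ locally uniformly as
$r\to0$. If $a=0$, then $v_r(0,\lambda)\to-\infty$ for each $\lambda>0$.
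\end{prop}

\begin{proof}
If $z_0\in Y$, then $z_0$ is a minimum of $H$. So $a=0$, and
$v_r(0,\lambda)=-\infty$ for $\lambda>0$. Assume that $z_0\notin Y$. We have
$\varphi_r\to|\zeta|^2$ in $C^\infty_{\rm loc}$. By \eqref{ADAPTED} and Lemmas
\ref{ENV} and \ref{TRANSPORT}, the following statements hold on any given compact
set once $r$ is small.
\begin{itemize}
\item[(i)] $v_r\le0$ is concave in $\lambda$, and $\varphi_r+v_r(\cdot,\lambda)$ is
psh or identically $-\infty$.
\item[(ii)] If the compact set lies in $\{ax>\lambda\}$, then $v_r=0$ on it. If it
lies in $\{ax<\lambda\}$, then $\varphi_r+v_r(\cdot,\lambda)$ is maximal near it
(or identically $-\infty$).
\item[(iii)] If $|\zeta-\zeta'|\le\delta$ and $rv_r(\zeta',\lambda)\ge-\delta$,
with $\delta>0$ bounded, then
$v_r(\zeta,\lambda-C_0\delta)\ge v_r(\zeta',\lambda)$.
\end{itemize}

{\it The case $a>0$.} Fix $(\zeta,\lambda)$ and $\delta>(\lambda/a-x)_+$. Put
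$\lambda'=\lambda+C_0\delta$ and $\zeta^*=\zeta+(2+C_0/a)\delta\,\mathbf e$. Then
$a\Re\zeta_1^*-\lambda'\ge a\delta$, so $v_r(\zeta^*,\lambda')=0$ for small $r$. By
(i), the mean of $v_r(\cdot,\lambda')$ over the ball
$\B(\zeta^*,(3+C_0/a)\delta)$ is at least $-C\delta^2$. This ball contains
$\B(\zeta,\delta)$, and $v_r\le0$. Hence some $\zeta'\in\B(\zeta,\delta)$ has
$v_r(\zeta',\lambda')\ge-C'\delta^2$, and (iii) gives
\begin{equation}\label{QUAD}
v_r(\zeta,\lambda)\ge-C'\delta^2 .
\end{equation}
Here $C'$ depends only on $a$, $C_0$ and $m$, and the required smallness of $r$ is
locally uniform in $(\zeta,\lambda)$.

So the $v_r$ are locally uniformly bounded. By concavity they are locally
uniformly Lipschitz in $\lambda$. Then (iii) gives
$|v_r(\zeta,\lambda)-v_r(\zeta',\lambda)|\le C(|\zeta-\zeta'|+r)$ on compact sets.
Therefore every sequence $r\to0$ has a subsequence along which $v_r$ converges
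locally uniformly to a continuous function $v$.

By \eqref{QUAD}, $-C'(\lambda/a-x)_+^2\le v\le0$. Thus $v$ is bounded on every set
$\{|x|,|\lambda|\le R\}$, and by concavity it is uniformly Lipschitz in $\lambda$
on every such set. In the limit, (iii) becomes
$v(\zeta,\lambda-C_0|\zeta-\zeta'|)\ge v(\zeta',\lambda)$. Hence
$v(\cdot,\lambda)$ is Lipschitz on each slab. By (i) and (ii),
$|\zeta|^2+v(\cdot,\lambda)$ is psh, and maximal on $\{x<\lambda/a\}$. A
translation changes $|\zeta|^2$ by a pluriharmonic function, so
Lemma \ref{LIOUVILLE} gives $v=-2(\lambda/a-x)_+^2$. The limit is the same for all
subsequences.

{\it The case $a=0$.} Suppose that $\lambda>0$ and $v_r(0,\lambda)\ge-C$ along a
sequence $r\to0$. Let $\delta=\lambda/(2C_0)$. The sub-mean value inequality on
$\B(0,1+\delta)$ and (iii) give, as above, $v_r(\cdot,\lambda/2)\ge-C'$ on
$|\zeta|\le1$. Let $0<\eps<\lambda/2$. For small $r$ we have $v_r(\cdot,-\eps)=0$
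on $|\zeta|\le1$, so $v_r(\cdot,\eps)\ge-4\eps C'/\lambda$ there by concavity.
Comparing the maximal function $\varphi_r+v_r(\cdot,\eps)$ with a constant, we get
\[
0\ge v_r(0,\eps)\ge\min_{|\zeta|=1}\varphi_r-4\eps C'/\lambda .
\]
This is impossible when $\eps$ and then $r$ are small.
\end{proof}

\subsection{Proof of Theorem \ref{INTERFACE}}

Fix $\zeta\in\C^m$, with $\zeta=0$ if $a=0$, and let $z_k=\zeta/\sqrt k$. Put
\[
G_k(\lambda)=\frac{\Pi_{k,E+\lambda/\sqrt k}(z_k)}{\Pi_k(z_k)},\qquad
G(\lambda)=\begin{cases}\Erf(2x-2\lambda/a),&a>0,\\
\one_{\lambda<0},&a=0.\end{cases}
\]
By \eqref{RATIO}, $G_k$ is the tail function of the spectral measure of
$(A_k-kE)/\sqrt k$ in the state $e_{z_k}$. The function $G$ is the tail function of
a probability measure with mean $ax$. By Theorem \ref{BULK},
\begin{equation}\label{DOM}
|G_k(\lambda)-G(\lambda)|\le Ce^{-c|\lambda|}.
\end{equation}

{\it Upper bound.} We claim that $\limsup_kG_k(\lambda)\le G(\lambda)$ for
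$\lambda\neq0$. If $a=0$, this follows from \eqref{BW} and
Proposition \ref{BLOWUP} with $r=k^{-1/2}$. Let $a>0$, and choose
$s_k=\tilde f_ke_L^k\in\scal_{k,E_k}$ with $\|s_k\|\le1$ and
$|s_k(z_k)|^2=\Pi_{k,E_k}(z_k)$. By \eqref{BW}, the functions
$f_k=k^{-m/2}\tilde f_k(\cdot/\sqrt k)$ satisfy
$|f_k|^2\le Ce^{\varphi_r+v_r(\cdot,\lambda)}$, so they form a normal family. At
$z_0$ the volume form $dV$ is $\pi^{-m}$ times Lebesgue measure. By Fatou's lemma
and Proposition \ref{BLOWUP}, every limit of the $f_k$ satisfies the hypotheses of
Lemma \ref{PW} with $t=\lambda/a$. This proves the claim. With \eqref{DOM} it gives
\begin{equation}\label{PLUS}
\int_\R(G_k-G)_+\,d\lambda\to0 .
\end{equation}

{\it Lower bound.} The integral of $G_k-G$ is the difference of the two means. So
\eqref{MEANINEQ} gives
\[
\int_\R(G_k-G)\,d\lambda\ge\int_M\sqrt k\,(H-E)|e_{z_k}|^2dV-ax-Ck^{-1/2}.
\]
In the variable $\eta=\sqrt kz$, the function $\sqrt k(H-E)$ tends to $a\Re\eta_1$,
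and by \eqref{NEAR} the density of $|e_{z_k}|^2dV$ tends to
$\pi^{-m}e^{-|\eta-\zeta|^2}$. The Lipschitz bound on $H$ and \eqref{AGMON}
justify dominated convergence. Hence the right side tends to $0$.

Together with \eqref{PLUS}, this shows that $G_k-G\to0$ in $L^1(\R)$. The functions
$G_k$ are monotone, so $G_k\to G$ at every point of continuity of $G$. This proves
(2), and it proves \eqref{KERNEL} for $\eta=\zeta$.

The functions on the left of \eqref{KERNEL} are holomorphic in $(\zeta,\bar\eta)$,
and they are locally uniformly bounded by the Cauchy--Schwarz inequality. Any limit
of this normal family is determined by its values on $\eta=\zeta$. This proves (1).
\qed

\section{The remainder estimate: Proof of Theorem \ref{SHARP}(a)}

We prove the $\Erf$ law with remainder for the spectral projections of a Kostant
operator on $L^2(M,L^k)$, and then compare them with $\Pi_{k,E}$.

\subsection{A Berry--Esseen estimate}

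The following is a prequantum version of the central limit theorem of \cite{ZZ2}.
It is simpler, because $e^{i\theta B_k}$ is explicit.

\begin{prop}\label{BE}
Let $B_k$ be the Kostant operator of $f\in C^\infty(M)$, and let $\kcal$ be a
compact set on which $df\ne0$. Uniformly in $z\in\kcal$ and $E\in\R$,
\[
\|\one_{[kE,\infty)}(B_k)e_z\|^2=
\Erf\left(\sqrt{4\pi k}\,\frac{f(z)-E}{|\nabla f(z)|}\right)+O(k^{-1/2}).
\]
\end{prop}

\begin{proof}
Use coordinates $w$ adapted to $f$ at $z$, and let
$q=a/2=|\nabla f(z)|/\sqrt{4\pi}$. Put $b_k=(B_k-kf(z))/\sqrt k$ and
\[
\Psi_k(\tau)=\lan e^{i\tau b_k}e_z,e_z\ran,\qquad\Psi(\tau)=e^{-q^2\tau^2/2}.
\]
In the unit frame, $B_k-kf(z)=-iX+kV$, where
\[
X=q\frac\pa{\pa\Im w_1}+O(|w|),\qquad
V=f-f(z)-\Im\pa\varphi(X)=q\Re w_1+O(|w|^2).
\]
Pass to the variable $\zeta=\sqrt kw$. Let $|\zeta|,|\tau|\le\eps\sqrt k$ with
$\eps$ small, and write $R=|\zeta|+|\tau|$. Integration along the flow gives
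$(e^{i\tau b_k}F)(\zeta)=e^{i\vartheta}F(\zeta^\tau)$, with $\vartheta$ real and
\[
\zeta^\tau=\zeta+iq\tau\mathbf e+O(k^{-1/2}R^2),\qquad
\vartheta=q\tau x+O(k^{-1/2}R^3).
\]
The leading terms define the group generated by $b=q(x-i\pa_y)$. For
$\Gamma=e^{-|\zeta|^2/2}$, a Gaussian integral gives
$\pi^{-m}\int(e^{i\tau b}\Gamma)\Gamma=\Psi(\tau)$.

By \eqref{NEAR}, both $F_k-\Gamma$ and $b_kF_k-b\Gamma$ are
$O(k^{-1/2}e^{-c|\zeta|^2})+O(k^{-\infty})$. The rescaled volume form has density
$\pi^{-m}(1+O(k^{-1/2}|\zeta|))$. Since $q$ is bounded below and $\eps$ is small,
every $\zeta'$ on the segment from $\zeta+iq\tau\mathbf e$ to $\zeta^\tau$
satisfies $|\zeta|+|\zeta'|\ge cR$. Consequently the integrands of $\Psi_k(\tau)$
and of $\Psi_k'(\tau)=i\lan e^{i\tau b_k}b_ke_z,e_z\ran$ differ from those of
$\Psi(\tau)$ and $\Psi'(\tau)$ by $O(k^{-1/2}e^{-cR^2})+O(k^{-\infty})$. The
complement of $|\zeta|\le\eps\sqrt k$ contributes $O(k^{-\infty})$, by
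\eqref{AGMON}, unitarity and the bound $\|b_ke_z\|\le C\sqrt k$. Thus
\[
|\Psi_k-\Psi|+|\Psi_k'-\Psi'|\le Ck^{-1/2}e^{-c\tau^2}+O(k^{-\infty}),
\qquad|\tau|\le\eps\sqrt k .
\]
By Esseen's inequality \cite[XVI.3]{Fe}, the distribution functions with
characteristic functions $\Psi_k$ and $\Psi$ differ by at most
\[
\frac1\pi\int_{|\tau|\le\eps\sqrt k}\frac{|\Psi_k(\tau)-\Psi(\tau)|}{|\tau|}\,d\tau
+\frac C{\eps q\sqrt k}=O(k^{-1/2}).
\]
For $|\tau|\le1$ we used $\Psi_k(0)=\Psi(0)$ and the estimate of the derivative.
\end{proof}

\subsection{Holomorphic discs and the spectrum of $B_k$}

Assume now that we are in case (a). We quote the following from
\cite[Theorems 1.1, 1.4, 1.10 and Section 6]{RW2}, where the sets $\{u_t<0\}$ are
identified with the sublevel sets of the Hamiltonian of the canonical tubular
neighborhood.

\begin{theo}[Ross--Witt Nystr\"om]\label{RWN}
There is $\Lambda>0$ such that $H$ is $C^\infty$ on $W=\{H<\Lambda\}$ and generates
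a circle action $g^\theta$ on $W$, which fixes $Y$ and is free on $W\setminus Y$.
For $z\in W\setminus Y$ there is a smooth map $\gamma:\overline\D\to M$,
holomorphic in the unit disc $\D$ and depending smoothly on $z$, such that
\[
\gamma(e^{i\theta})=g^\theta z,\qquad\gamma(0)\in Y,\qquad
\int_\D\gamma^*\omega=H(z).
\]
\end{theo}

Differentiating the last identity in $z$ shows that the generator is
$\frac1{2\pi}J\nabla H$, in agreement with our conventions. The action is
symplectic, but in general it is not holomorphic.

Choose $\max_\kcal H<E_1<E_2<E_3<\Lambda$. Let $\chi:\R\to[0,1]$ be smooth, equal to
$1$ on $(-\infty,E_3]$ and to $0$ near $[\Lambda,\infty)$. Then $f=\chi(H)H$ is
smooth on $M$, $f\le H$, and the flow of $f$ preserves $H$. Let $B=B_k$ be its
Kostant operator, and write $A=A_k$. Let $\Theta$ be multiplication by the
indicator function of $\{H\ge E_3\}$; it commutes with $B$. For $j\in\R$ define
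orthogonal projections on $L^2(M,L^k)$ by
\[
P_j=\Pi_{k,j/k},\qquad Q_j=\one_{[j,\infty)}(B),\qquad Q_j'=(1-\Theta)Q_j+\Theta .
\]

\begin{lem}\label{INCLUSION}
$P_j\le Q_j'$ for every $j\in\R$.
\end{lem}

\begin{proof}
Let $z\notin Y$ with $t=H(z)<E_3$, and let $\gamma$ be its disc. Choose a frame $e$
of $\gamma^*L$ which is smooth on $\overline\D$ and holomorphic in $\D$. After
multiplying by an outer function, we may assume that $|e|=1$ on $\pa\D$. Then
$p=-\log|e|^2$ satisfies $dd^cp=\gamma^*\omega$, and $p=0$ on $\pa\D$.

The function $u_t\circ\gamma+p-t\log|\tau|^2$ is subharmonic on
$\D\setminus\{0\}$. It is bounded above because $\gamma(0)\in Y$, so it is $\le0$
by the maximum principle. Proposition \ref{BLOWUP}, applied at
$\gamma(e^{i\theta})$, gives $u_t(\gamma(re^{i\theta}))=O((1-r)^2)$ as $r\to1$. It
follows that $\pa_rp\ge2t$ on $\pa\D$. But
\[
\frac1{4\pi}\int_0^{2\pi}\pa_rp\,d\theta=\int_\D\gamma^*\omega=t .
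\]
Hence $\pa_rp=2t$, and $\nabla_{\pa_\theta}e=-\pa p(\pa_\theta)\,e=-it\,e$ on
$\pa\D$.

Let $s\in\scal_{k,j/k}$ and write $\gamma^*s=Fe^k$. The last identity shows that
\[
(e^{i\theta B}s)(z)=F(e^{i\theta})\,e^k(1).
\]
The function $F$ is holomorphic and vanishes to order at least $j$ at $0$. So
$\theta\mapsto e^{i\theta B}(1-\Theta)s$ is $2\pi$-periodic and has only Fourier
modes $\ge j$. That is, $(1-\Theta)s$ lies in the range of $Q_j$, and $Q_j's=s$.
\end{proof}

For $i=1,2$, let $\lcal_i$ be the orthogonal complement of $\scal_{k,E_i}$ in
$H^0(M,L^k)$. These spaces are invariant under $A$, and $\lcal_1\subset\lcal_2$.

\begin{lem}\label{CLOSE}
$\|(A-B)s\|\le C\|s\|$ for $s\in\lcal_1$, with $C$ independent of $k$.
\end{lem}

\begin{proof}
First let $s\in\lcal_2$ be a unit vector. Then $|s|^2\le\Pi_k-\Pi_{k,E_2}$
pointwise, so $\|\Theta s\|=O(k^{-\infty})$ by Theorem \ref{BULK}. By
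Lemma \ref{INCLUSION}, $(1-\Theta)s$ lies in the range of $Q_0$, and
\begin{align*}
\lan As,s\ran=\int_0^{kE_2}\|P_js\|^2dj
&\le\int_0^\infty\|Q_j(1-\Theta)s\|^2dj+kE_2\|\Theta s\|^2\\
&=\lan Bs,(1-\Theta)s\ran+kE_2\|\Theta s\|^2=\lan Bs,s\ran+O(k^{-\infty}).
\end{align*}
In the other direction, $\lan As,s\ran\ge\lan Bs,s\ran-C$ by \eqref{MEANINEQ},
Lemma \ref{TUYNMAN} and $f\le H$. By polarization,
\begin{equation}\label{FORM}
|\lan(A-B)s,s'\ran|\le C
\end{equation}
for all unit vectors $s,s'\in\lcal_2$.

Now let $s\in\lcal_1$ be a unit vector. It remains to prove \eqref{FORM} for unit
vectors $s'\perp H^0(M,L^k)$ and for unit vectors $s'\in\scal_{k,E_2}$. In both
cases $\lan As,s'\ran=0$. The first case then follows from Lemma \ref{TUYNMAN}. In
the second, let $\Theta'$ be multiplication by the indicator function of
$\{H\ge(E_1+E_2)/2\}$. By Theorem \ref{BULK}, both $\|\Theta's\|$ and
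$\|(1-\Theta')s'\|$ are $O(k^{-\infty})$. Since $\Theta'$ commutes with $B$,
\[
\lan Bs,s'\ran=\lan\Theta's,Bs'\ran+\lan Bs,(1-\Theta')s'\ran=O(k^{-\infty}).
\qedhere
\]
\end{proof}

\subsection{Comparison of the spectral projections}

We need a variant of the Davis--Kahan estimate \cite{DK}.

\begin{lem}\label{PERTURB}
Let $B$ and $\tilde A=B+R$ be self-adjoint operators with $R$ bounded. Let $e$ be a
vector such that $\|\one_{[x,x+1)}(B)e\|^2\le\eps$ for all $x\in\R$. Then for all
$j\in\R$,
\[
\|\one_{[j,\infty)}(\tilde A)e-\one_{[j,\infty)}(B)e\|\le(2+8\|R\|)\sqrt\eps .
\]
\end{lem}

\begin{proof}
We may take $j=0$. Call the two projections $P$ and $Q$, so that
$P-Q=P(1-Q)-(1-P)Q$. Let $v$ lie in the spectral subspace of $B$ for $[l,2l)$, with
$l>0$. Differentiating $(1-P)e^{\sigma\tilde A}e^{-\sigma B}v$ in $\sigma$ gives
\[
(1-P)v=-\int_0^\infty(1-P)e^{\sigma\tilde A}Re^{-\sigma B}v\,d\sigma .
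\]
The operator $(1-P)e^{\sigma\tilde A}$ has norm at most one, so
$\|(1-P)v\|\le\|R\|\|v\|/l$. Decompose $Qe$ according to the intervals $[0,1)$ and
$[2^n,2^{n+1})$, $n\ge0$. The pieces have norms at most $\sqrt\eps$ and
$2^{n/2}\sqrt\eps$. Hence
\[
\|(1-P)Qe\|\le\Big(1+\|R\|\sum_{n\ge0}2^{-n/2}\Big)\sqrt\eps
\le(1+4\|R\|)\sqrt\eps .
\]
The same argument with signs reversed bounds $P(1-Q)e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SHARP}{\rm(a)}]
Let $\mathsf P$ be the orthogonal projection onto $\lcal_1$. Put
$D=(A-B)\mathsf P$ and $R=D+D^*-\mathsf PD$. Since $\mathsf PD$ is self-adjoint, so
is $R$, and $R=A-B$ on $\lcal_1$. By Lemma \ref{CLOSE}, $\|R\|\le C$. The operator
$\tilde A=B+R$ agrees with $A$ on the invariant subspace $\lcal_1$. Hence
$\one_{[j,\infty)}(\tilde A)=P_j$ on $\lcal_1$.

Let $z\in\kcal$ and $j=kE$. By Theorem \ref{BULK}, \eqref{RATIO} and \eqref{AGMON},
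both $\|(1-\mathsf P)e_z\|$ and $\|\Theta e_z\|$ are $O(k^{-\infty})$. By
Proposition \ref{BE}, the vector $e_z$ satisfies the hypothesis of
Lemma \ref{PERTURB} with $\eps=Ck^{-1/2}$. Therefore
\[
\|(Q_j'-P_j)e_z\|\le Ck^{-1/4},
\]
uniformly in $z$ and $j$. By Lemma \ref{INCLUSION}, $Q_j'-P_j$ is an orthogonal
projection. So the error in the densities is the square of this norm:
\[
0\le\|Q_j'e_z\|^2-\|P_je_z\|^2=\|(Q_j'-P_j)e_z\|^2\le Ck^{-1/2}.
\]
Finally $\|Q_j'e_z\|^2=\|Q_je_z\|^2+O(k^{-\infty})$, and $f=H$ near $\kcal$. The
theorem follows from Proposition \ref{BE}, \eqref{RATIO} and \eqref{AGMON}.
\end{proof}

\section{Example: Holomorphic $S^1$ actions and Theorem \ref{SHARP}(b)}
\label{CIRCLE}

Let $f$ generate a non-trivial holomorphic $S^1$ action as in \cite{ZZ1}, with
$\min f=0$. Then $B_k$ preserves $H^0(M,L^k)$, and its eigenspaces there are the
weight spaces. Let $Y=f^{-1}(0)$. Near a point of $Y$ there are an invariant
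holomorphic frame and coordinates $(w,y)$ in which $Y=\{w=0\}$ and the action is
$w_i\mapsto e^{ia_i\theta}w_i$, with integers $a_i\ge1$. In this frame $B_k$ acts
on holomorphic sections as $\sum a_iw_i\pa/\pa w_i$.

Put $N=\prod a_i$ and $\kappa=1/N$. Let $\ical$ be the ideal which is trivial off
$Y$, and which near $Y$ is generated by the monomials $w^\alpha$ of weight
$\sum a_i\alpha_i\ge N$. Then $\varrho\asymp\max_i|w_i|^{2/a_i}$. Thus
$s\in\scal_{k,E}$ exactly when every monomial in its expansion along $Y$ has weight
at least $kE$. Hence $A_k$ is the restriction of $B_k$ to $H^0(M,L^k)$.

The quantity $k^{-1}\lan A_ke_z,e_z\ran$ tends to $H(z)$ by Theorem \ref{BULK}, and
to $f(z)$ by Lemma \ref{TUYNMAN}. So the function $H$ of Definition \ref{HDEF} is
the Hamiltonian $f$, and Theorem \ref{SHARP}(b) is Proposition \ref{BE}. The
formula in \cite[Theorem 4]{ZZ1} is stated for the complementary range of weights,
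and follows from $1-\Erf(x)=\Erf(-x)$.

\end{document}
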